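\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{a4wide}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bfc}{\mathbf{c}}
\newcommand{\bft}{\mathbf{t}}
\newcommand{\bfT}{\mathbf{T}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\Aut}{Aut}
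\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Hilbert's Irreducibility Theorem for Curves over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K=\FF_q(u)$, with $q$ any prime power, and let $C$ be any smooth projective curve of genus at least $2$ over $K(T_1,\ldots,T_n)$. Substitute monic polynomials of degree $d$ for the $T_i$. We show that, outside a proportion $O(q^{-cd})$ of the substitutions, every $K$-rational point of the resulting curve is the specialization of a rational point of $C$. In genus one the same holds for points of height $O(d)$, provided that the $j$-invariant depends on the parameters.
\end{abstract}

\maketitle

\section{Introduction}

In its Diophantine form, Hilbert's irreducibility theorem concerns an equation $f(\bfT,X)=0$ with parameters $\bfT=(T_1,\ldots,T_n)$ and one unknown. It asserts that for most integer tuples $\bft$, the rational solutions of $f(\bft,X)=0$ are the values at $\bft$ of the solutions in $\QQ(\bfT)$. The statement about irreducibility follows by applying this to resolvents. Cohen \cite{Cohen} bounded the number of exceptional tuples. Bary-Soroker and Entin \cite{BE} did so over $\FF_q(u)$, where the exceptions form a proportion $O(dq^{-d/2})$ of the tuples of monic polynomials of degree $d$. See also Paredes and Sasyk \cite{PaSa}.

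It is an old question what survives when there are two unknowns, so that the equation defines a family of curves. Davenport, Lewis and Schinzel \cite{DLS} treated conics. In genus one, Cassels and Schinzel \cite{CS} showed that the parity conjecture can force new points on every member of a family. In genus at least two one expects Hilbert's theorem to remain true. For the universal families of plane curves and of odd hyperelliptic curves over $\QQ$, this is conjectured in \cite{PV} and \cite{PS}, and Poonen and Stoll \cite{PS} prove it for a proportion of the curves that tends to $1$ with the genus.

For an arbitrary family it is hard to produce even one fibre without new points. Bresciani \cite{Bresciani} obtained a qualitative theorem from the weak Bombieri--Lang conjecture, and Corvaja and Zannier \cite{CZ} obtained one when the total space is an abelian variety. The difficulty is that the total space may be rational, and that there need be no local obstruction with which to sieve.

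We settle the question for every family of smooth curves of genus at least two over $\FF_q(u)$, for every $q$. Let $M_d\subseteq\FF_q[u]$ be the set of monic polynomials of degree $d$.

\begin{theorem}\label{thm:main}
Let $K=\FF_q(u)$ and let $C$ be a smooth projective geometrically connected curve of genus $g\geq2$ over $K(\bfT)$. Let $H_C(d)$ be the number of $\bft\in M_d^n$ such that every point of $C_\bft(K)$ is the specialization of a point of $C(K(\bfT))$. There is $c=c(C,q)>0$ such that
\[
	\frac{H_C(d)}{q^{dn}}=1+O_{C,q}(q^{-cd}).
\]
\end{theorem}

The family may be isotrivial, its moduli map may be inseparable, and its bad reduction may be wild. In genus one we show that new points, if there are any, are almost always large. Here $h$ is the logarithmic height in a fixed projective embedding.

\begin{theorem}\label{thm:genusone}
Let $C$ be a smooth projective geometrically connected curve of genus one over $K(\bfT)$ whose $j$-invariant is not in $K$, and let $\Lambda>0$. There is $c>0$ such that for all but $O(q^{(n-c)d})$ tuples $\bft\in M_d^n$, every $P\in C_\bft(K)$ with $h(P)\leq\Lambda d$ is the specialization of a point of $C(K(\bfT))$.
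\end{theorem}

\begin{remark}
The proofs give a very small $c$, and we do not determine the best one. They use differentiation with respect to $u$, so they say nothing about number fields.
\end{remark}

The proof has three steps. First, we bound the number of polynomial solutions of a system in terms of their tangent spaces (Theorem~\ref{thm:count}). B\'ezout's inequality gives such a bound with a loss that is exponential in the degree of the solutions (see e.g.\ \cite[\S4]{BBCL}), which is affordable only for large $q$. We avoid this loss by constructing auxiliary differential polynomials. The gain comes from the divergence of the harmonic series, as it does for the jet differentials of Green and Griffiths \cite{GG} and Demailly \cite{Demailly}. A closely related interpolation in Hasse derivatives is due to Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ}, who used it to list decode Reed--Solomon codes; see also \cite{Jeronimo}.

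Second, we prove a Hilbert theorem for rigid solutions in any number of unknowns (Theorem~\ref{thm:rigid}). If many fibres carry such a solution, the first step forces these solutions to deform with the parameter to high order. The argument of Borel and Dwork \cite{Dwork} then shows that the deformations are rational. This is in the spirit of the algebraicity theorems of Bost \cite{Bost}; for related slope arguments over $\mathbb C$ see \cite{Brody}.

Third, we show that points on curves become rigid, in suitable coordinates, after a Frobenius twist. Their height is controlled by Grauert's method, in the form given to it by Buium and Voloch \cite{BV}. This confines the points to a fixed hypersurface, to which the theorem of Bary-Soroker and Entin applies. Its inseparable case is needed here.

\begin{corollary}\label{cor:eq}
Let $f\in K[\bfT,X,Y]$, and assume that the curve $f=0$ is birational over $K(\bfT)$ to a curve as in Theorem~\ref{thm:main}. If $f=0$ has no solution in $K(\bfT)$, then $f(\bft,X,Y)=0$ is soluble in $K$ for only $O(q^{(n-c)d})$ tuples $\bft\in M_d^n$, for some $c>0$. In particular, the tuples for which it is insoluble meet every congruence class and include a Zariski dense set of tuples of primes.
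\end{corollary}

Indeed, Theorem~\ref{thm:main} deals with the open set on which the birational map is an isomorphism, and Lemma~\ref{lem:finite} deals with its complement. For the last sentence, a congruence class has positive density and the tuples of primes have density $\gg d^{-n}$.

\section{Set-up and preliminaries}

Throughout, $p$ is the characteristic of $K=\FF_q(u)$ and $L=K(\bfT)$. Logarithms are to base $q$, and implied constants may depend on $q$. The absolute values $|\cdot|_w$ of $K$ are normalized so that $|z|_\infty=q^{\deg z}$ and the product formula holds. We put $h(z)=\sum_w\log\max(1,|z|_w)$. There are $O(q^{2m})$ elements of $K$ of height at most $m$. A property holds for \emph{almost all} $\bft$ if, for some $c>0$, it fails for $O(q^{(n-c)d})$ tuples $\bft\in M_d^n$.

We use the standard Schwartz--Zippel bounds. A variety in $\Af^N$ of degree $\delta$ and dimension $e$ has at most $\delta(\#S)^e$ points in a grid $S^N$. A nonzero polynomial of degree $\delta$ vanishes on at most a proportion $\delta/\min_i\#S_i$ of $S_1\times\cdots\times S_N$.

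\begin{lemma}\label{lem:bound}
If $G\in K[\bfT,\bfT']$ is nonzero, then $G(\bft,d\bft/du)\neq0$ for almost all $\bft$.
\end{lemma}

\begin{proof}
Write each entry of $\bft$ as $t=u^d+\sum_{i<p}u^ia_i$ with $a_i\in\FF_q[u^p]$. The $a_i$ range independently over sets of size at least $q^{\lfloor d/p\rfloor}$, and $(t,dt/du)$ is a surjective affine function of them. Now apply the second bound above.
\end{proof}

A curve $C$ over $L$, closed in an affine or projective space, spreads out to a family $\cC\to U$ over a dense open $U\subseteq\Af^n_K$. Its fibres are the curves $C_\bft$. Tuples outside $U$ count as exceptions, and we shrink $U$ freely. We call $P\in C_\bft(K)$ \emph{generic} if some $\sigma\in C(L)$ is defined at $\bft$ and has $\sigma(\bft)=P$. The value at $P$ of a fixed rational map has height $O(h(P)+d)$, so the choice of embedding is immaterial.

The result of Bary-Soroker and Entin that we need is the following.

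\begin{theorem}[{\cite[Theorem 4.3]{BE}}]\label{thm:BE}
Let $f\in\FF_q[u,\bfT,X]$ be irreducible over $K$ and of positive degree in $X$, with $\deg_{\bfT,X}f\leq\lambda$ and $\deg_uf\leq\lambda d$. Then $f(\bft,X)$ is irreducible over $K$ for all but $O_{\lambda,n}(dq^{(n-1/2)d})$ tuples $\bft\in M_d^n$.
\end{theorem}

\begin{lemma}\label{lem:finite}
Let $C$ be an irreducible curve over $L$.
\begin{enumerate}
\item Let $x_1,\ldots,x_N$ be the coordinates of an affine chart. Let $R_1,\ldots,R_N\in\FF_q[u,\bfT,X]$ be nonzero, with $\deg_{\bfT,X}R_i\leq\lambda$ and $\deg_uR_i\leq\lambda d$. For all but $O_{C,\lambda}(dq^{(n-1/2)d})$ tuples $\bft$, every $P\in C_\bft(K)$ with $R_i(\bft,x_i(P))=0$ for all $i$ is generic.
\item Fix a proper closed subset of $\cC$. For almost all $\bft$, every point of $C_\bft(K)$ in this subset is generic.
\end{enumerate}
\end{lemma}

\begin{proof}
Factor the $R_i$ over $K$. By Theorem~\ref{thm:BE} we may assume that the factors keep their degree in $X$ at $\bft$, and that the nonlinear ones stay irreducible. Then $P=\xi(\bft)$, where $\xi\in L^N$ is one of $O(1)$ tuples of roots of the $R_i$. If $\xi$ does not lie on $C$, then $\xi(\bft)$ lies on $C_\bft$ for only $O(q^{(n-1)d})$ tuples. This proves (1). A proper closed subset has finite generic fibre, so in each chart its coordinates satisfy fixed equations $R_i=0$. This gives (2).
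\end{proof}

\section{Counting solutions}

In this section $F=(F_1,\ldots,F_r)$ is a system of polynomials in $K[X_1,\ldots,X_N]$, and $N$, $r$ and the degrees in $X$ are at most $D$. Its Jacobian matrix is $J$. No estimate depends on the coefficients of $F$, which we take to be in $\FF_q[u]$.

\begin{theorem}\label{thm:count}
Let $0\leq m_1,\ldots,m_N\leq m$ be integers. For a solution $x\in\FF_q[u]^N$ of $F=0$ with $\deg x_i<m_i$, put
\[
	\Theta_x=\{v\in\FF_q[u]^N:\ \deg v_i<m_i,\ J(x)v=0\}.
\]
For every $\epsilon>0$, the number of such solutions with $\dim_{\FF_q}\Theta_x\leq e$ is $O_{D,\epsilon}(q^{e+\epsilon m})$.
\end{theorem}

We shall reduce to the following situation. Let $k\supseteq\FF_q$ be an infinite field, and let $H_1,\ldots,H_r\in k[u]$ have degrees $b_j\geq0$ with $\sum b_j=\sum m_i$. Let $0<\eta<1$ and $s=\lceil\eta m\rceil$. Let $Z$ be the set of solutions $x\in\FF_q[u]^N$ with $\deg x_i<m_i-s$ such that
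\begin{equation}\label{eq:nonsing}
	v\in k[u]^N,\quad\deg v_i<m_i,\quad H_j\mid(J(x)v)_j\ \text{ for all }i,j\quad\Longrightarrow\quad v=0.
\end{equation}
The Hasse derivatives $x^{(l)}$ are defined by $x(u+\xi)=\sum_lx^{(l)}(u)\xi^l$.

\begin{proposition}\label{prop:jets}
Put $\sigma=41D^2/\eta+16D+1$. For each $\kappa\geq1$ there is $W=W(D,\kappa)$ such that the following holds when $m$ is large in terms of $D,\eta,\kappa$. If $I\subseteq\{1,\ldots,N\}\times\{0,\ldots,\kappa-1\}$ satisfies
\[
	\sum_{(i,l)\in I}\frac1{l+1}\geq\sigma,
\]
then some nonzero polynomial over $k(u)$ of degree at most $W$ vanishes at $(x_i^{(l)})_{(i,l)\in I}$ for all $x\in Z$.
\end{proposition}

\begin{proof}
\emph{Step 1: a vector bundle.} Take variables $X_i^{(l)}$ of weight $l+1$ and $Y_j^{(l)}$ of weight $l+D$, for $i\leq N$, $j\leq r$ and $0\leq l<\kappa$. They form $\nu=N+r$ families, of which $Y_j$ is the $(N+j)$-th. Let $\cM$ be the set of exponent vectors of the monomials of weight at most $W$, and let $R$ be the $k(u)$-span of these monomials. For $\alpha\in\cM$, let $\alpha_i$ be the total degree in the $i$-th family. Put $m_{N+j}=0$, and for $G=\sum g_\alpha\cdot(X,Y)^\alpha\in R$ define
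\[
	\deg G=\max_\alpha\Big(\deg g_\alpha+\sum_{i\leq\nu}(m_i-s)\alpha_i\Big).
\]

Let $V_j^{(l)}$ be the formal $l$-th Hasse derivative of $V_j=(Y_j-F_j(X))/H_j$. It has weight at most $l+D$. It equals $Y_j^{(l)}/H_j$ plus terms involving only the $X$-variables and lower derivatives of $Y_j$. Hence the $(X,V)^\alpha$, $\alpha\in\cM$, form a second basis of $R$. In a lexicographic order the change of basis is triangular, with diagonal entries $\prod_jH_j^{-\alpha_{N+j}}$.

Let $R_0$ be the $k[u]$-span of the second basis. Together with $\deg$, it defines a vector bundle $\cR$ on $\PP^1_k$ with $H^0(\cR(b))=\{G\in R_0:\deg G\leq b\}$. By triangularity, $\cR$ is an iterated extension of the line bundles $\cO(\delta_\alpha)$, where
\begin{equation}\label{eq:delta}
	\delta_\alpha=\sum_{i\leq N}(s-m_i)\alpha_i+\sum_{j\leq r}(s+b_j)\alpha_{N+j}.
\end{equation}
The $\nu$ coefficients in \eqref{eq:delta} add up to $\nu s$, and their absolute values add up to at most $4Dm$.

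\emph{Step 2: many small sections.} Put $W_0=W/(\nu\kappa+1)$ and choose $\alpha\in\cM$ uniformly at random. Multiply the exponent of each variable $\iota$ by $\omega_\iota/W_0$, where $\omega_\iota$ is its weight. As $W\to\infty$, the resulting vector becomes uniformly distributed in the simplex $\{\xi_\iota\geq0,\ \sum\xi_\iota\leq\nu\kappa+1\}$. On this simplex the coordinates have mean $1$, variance less than $1$ and negative covariances. Also $\sum\omega_\iota^{-2}<2\nu\leq4D$. So we can fix $W$ with $W_0\geq1$ such that, for every set $S$ of variables, the degree $\alpha_S$ in these variables satisfies
\begin{equation}\label{eq:conc}
	\EE\,\Big|\frac{\alpha_S}{W_0}-\sum_{\iota\in S}\frac1{\omega_\iota}\Big|\leq4D.
\end{equation}

Let $\lambda=1+\frac12+\cdots+\frac1\kappa$. For each family, $\sum1/\omega_\iota$ lies between $\lambda-D$ and $\lambda$. Thus \eqref{eq:delta} and \eqref{eq:conc} give
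\[
	\EE\,|\delta_\alpha-\nu s\lambda W_0|\leq\Gamma:=20D^2mW_0.
\]
Write $\cR=\bigoplus\cO(e_i)$ and $\mu=\lfloor\nu s\lambda W_0\rfloor$. Since $h^1$ is subadditive in extensions,
\[
	\sum_i\max(\mu-e_i,0)=h^1(\cR(-\mu-1))\leq\sum_\alpha\max(\mu-\delta_\alpha,0)\leq\Gamma\,\#\cM.
\]
So at least half of the $e_i$ are at least $\mu-2\Gamma$. Put $a=\lfloor(\nu\lambda-41D^2/\eta)W_0\rfloor$, so that $as\leq\mu-2\Gamma$. The $k(u)$-span $R_1$ of $\{G\in R_0:\deg G\leq-as\}$ therefore has dimension at least $\#\cM/2$.

\emph{Step 3: vanishing.} Let $x\in Z$. We claim that every $G\in R_1$ vanishes to order at least $a$ at the point $X_i^{(l)}=x_i^{(l)}$, $Y_j^{(l)}=0$. Note that the $V_j^{(l)}$ vanish at this point.

Consider the $k$-space of pairs $(v,y)\in k[u]^N\times k^r$ with
\[
	\deg v_i\leq m_i,\qquad(J(x)v)_j\equiv y_j\pmod{H_j}.
\]
Its dimension is at least $\nu$, since $\sum b_j=\sum m_i$. By \eqref{eq:nonsing}, the map to $k^\nu$ that records $y$ and the coefficient of $u^{m_i}$ in each $v_i$ is injective, hence bijective. It follows that a $k$-basis $f_1,\ldots,f_\nu$ of this space is a $k(u)$-basis of $k(u)^\nu$.

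Suppose that $G\in R_0$ has $\deg G\leq-as$ and vanishes to exact order $b<a$. Let $G_b$ be its leading form at our point. Let $f=(v,y)$ be a $k$-linear combination of the vectors $u^lf_i$ with $l<\kappa$, and evaluate $G_b$ at the tangent vector $(f^{(l)})_{l<\kappa}$. In the coordinates $(X,V)$, this tangent vector consists of the Hasse derivatives of the polynomials $v_i$ and $(y_j-(J(x)v)_j)/H_j$. So the value lies in $k[u]$. In the coordinates $(X,Y)$, we see that its degree is at most $-as+b(s+\kappa)$. This is negative for large $m$, so the value is zero.

The tangent vectors attached to the $\nu\kappa$ vectors $u^lf_i$ form a $k(u)$-basis of the tangent space, because the $(u+\xi)^lf_i(u+\xi)$ form a basis of $(k(u)[\xi]/\xi^\kappa)^\nu$. As $k$ is infinite, $G_b=0$. This contradiction proves the claim.

\emph{Step 4: elimination.} Let $S$ consist of all variables other than the $X_i^{(l)}$ with $(i,l)\in I$. By \eqref{eq:conc}, at least three quarters of the $\alpha\in\cM$ satisfy
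\[
	\alpha_S\leq(\nu\lambda-\sigma+16D)W_0<a.
\]
Comparing dimensions, we find a nonzero $G\in R_1$ of degree less than $a$ in the variables of $S$. For $x\in Z$, substitute $x_i^{(l)}$ for the other variables. The result has degree less than $a$ and a zero of order at least $a$, so it vanishes identically. Any nonzero coefficient of $G$, viewed as a polynomial in the variables of $S$, is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
We first show that $\#Z=O_{D,\eta}(q^{\eta m})$. Take $\kappa=p^{i_0}$ with $i_0=\lceil2\sigma/\eta\rceil$. The polynomials of Proposition~\ref{prop:jets} cut out a closed subset of $\Af^{N\kappa}$ that contains $(x^{(l)})_{l<\kappa}$ for every $x\in Z$. By B\'ezout's inequality, it has $O(1)$ geometric components, each of degree $O(1)$.

Fix a component, and choose a transcendence basis $I$ among its coordinates greedily, in order of increasing $l$. Then $\sum_I1/(l+1)<\sigma$. The number $n_i$ of elements of $I$ with $l<p^i$ is the dimension of the projection of the component to the coordinates with $l<p^i$. Since
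\[
	\sum_{i=1}^{i_0}\frac{n_i}{p^i}\leq\sum_I\frac2{l+1}<2\sigma,
\]
some $Q=p^i$ has $n_i\leq\eta Q$. Write $x=\sum_{l<Q}u^ly_l$ with $y_l\in\FF_q[u^Q]^N$. Hasse derivatives of order less than $Q$ are $\FF_q[u^Q]$-linear, so $(x^{(l)})_{l<Q}$ is an invertible linear function of $(y_l)_{l<Q}$. The entries of the $y_l$ lie in a set of size at most $q^{m/Q+1}$. So the component accounts for $O(q^{(m/Q+1)\eta Q})=O(q^{\eta m})$ elements of $Z$.

Now let $x$ be any solution with $\dim\Theta_x\leq e$. If $\Theta_x\neq0$, then multiplying by a power of $u$ gives $v\in\Theta_x$ with $\deg v_i=m_i-1$ for some $i$. Lowering $m_i$ by one then lowers $\dim\Theta_x$ by one. After at most $e$ steps we reach bounds $m_i'\geq0$ such that $J(x)$ is injective on the vectors with $\deg v_i<m_i'$.

Let $k$ be generated over $\FF_q$ by independent transcendentals $\theta_{jl}$, and put $H_j=\prod_{l=1}^{b_j}(u-\theta_{jl})$. Begin with all $b_j=0$. If \eqref{eq:nonsing} fails for the bounds $m_i'$, it fails for some $v$ defined over the field generated by the $\theta_{jl}$ used so far. Some $(J(x)v)_j$ is nonzero, and so it does not vanish at $\theta_{j,b_j+1}$. Raising $b_j$ by one therefore lowers the dimension of the space of such $v$ by exactly one. We end with $\sum b_j=\sum m_i'$ and with \eqref{eq:nonsing}.

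Sort the solutions by the $m_i'$, the $b_j$, and the coefficients of each $x_i$ in degrees at least $m_i'-s$. There are at most $(Dm+1)^{2D}q^{e+Ds}$ classes. After translation by one of its members, each class lies in a set $Z$ for the translated system. Take $\eta=\epsilon/(D+2)$, assuming as we may that $\epsilon<1$.
\end{proof}

\begin{corollary}\label{cor:count}
For a solution $z\in K^N$ of $F=0$, put
\[
	\Theta'_z=\{v\in K^N:\ J(z)v=0,\ |v_i|_w\leq\max(1,|z_i|_w)^2\text{ for all }i,w\}.
\]
The number of solutions with all $h(z_i)\leq m$ and $\dim_{\FF_q}\Theta_z'\leq e$ is $O_{D,\epsilon}(q^{e+\epsilon m})$.
\end{corollary}

\begin{proof}
Fix the heights $h(z_i)$, write $z_i=a_i/b_i$ in lowest terms, and clear denominators. This gives a system in polynomial unknowns $a_i,b_i$ of degree at most $h(z_i)$. The formula $v_i=(\dot a_ib_i-a_i\dot b_i)/b_i^2$ maps $\Theta_{(a,b)}$ into $\Theta_z'$, with a kernel of dimension $N$. Apply Theorem~\ref{thm:count}.
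\end{proof}

\section{Rigid solutions}

Now let $F=(F_1,\ldots,F_r)$ be a system in $K[T,Z_1,\ldots,Z_N]$ with one parameter $T$. Assume that $N$, $r$ and the total degrees are at most $D$, and put $J=\partial F/\partial Z$. Let $t\in M_d$ and let $z\in(K^*)^N$ satisfy $F(t,z)=0$. For $v\in K^N$ put
\[
	\|v\|_w=\max_i\frac{|v_i|_w}{\max(1,|z_i|_w)^2}.
\]
We call $z$ \emph{rigid} if $\sum_w\log\|v\|_w\geq d/D$ for every nonzero $v\in\ker J(t,z)$.

\begin{theorem}\label{thm:rigid}
There is $c=c(D)>0$ with the following property. For all but $O_D(q^{(1-c)d})$ polynomials $t\in M_d$, every rigid solution $z$ with all $h(z_i)\leq Dd$ has the form $z=R(t)$, where $R\in K(T)^N$ has entries of degree at most $2D$ and $F(T,R)=0$.
\end{theorem}

Let $E$ be the set of $t$ for which the conclusion fails, and choose an offending solution $z$ for each $t\in E$. We may assume that $d$ is large. Adjoin an inverse of each unknown, together with the equation saying that it is the inverse. The list of unknowns is then closed under inversion, and for $v\in\ker J(t,z)$ we have
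\[
	\|v\|_w=\max_{i\in I_w}|v_i|_w,\qquad I_w=\{i:|z_i|_w\leq1\}.
\]

Put $\tau=T-t$, $r_\infty=q^d$, and $r_w=1$ for $w\neq\infty$. For $f=\sum f_j\tau^j\in K[T]$, let $\|f\|_w=\max_j|f_j|_wr_w^j$. As $|t|_w\leq r_w$, expanding in powers of $T$ gives the same norm. A \emph{$k$-jet} for $t$ is a vector $\bfc=(c_i)$ of polynomials in $K[T]$ of degree less than $k$ such that
\[
	\bfc(t)=z,\qquad F(T,\bfc)\equiv0\pmod{\tau^k}.
\]
Its \emph{defect} is $\sum_w\log e_w$, where $e_w=\max(1,\max_{i\in I_w}\|c_i\|_w)$. The $1$-jet $z$ has defect $0$.

\begin{lemma}\label{lem:extend}
Let $k\geq1$ and $0<\epsilon<1/(8kD)$. Among the $t\in E$ that have a $k$-jet of defect at most $\epsilon d$, all but $O_{D,k,\epsilon}(q^{(1-\epsilon)d})$ have a $(k+1)$-jet of defect at most $5k\epsilon d$.
\end{lemma}

\begin{proof}
The numbers $e_w$ correspond to an effective divisor of degree at most $\epsilon d$, so there are $O(q^{\epsilon d})$ possibilities for them. We fix one, and show that it accounts for $O(q^{(1-2\epsilon)d})$ exceptions. Let $y_0\in\FF_q[u]$ satisfy $|y_0|_w=1/e_w$ for $w\neq\infty$, and let $y_\infty$ be the power of $u$ with $|y_\infty|_\infty=1/e_\infty$.

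Write $k=bQ$, with $Q$ a power of $p$ and $p\nmid b$, and put $K_0=\FF_q(u^Q)$. Consider the congruence
\begin{equation}\label{eq:jetsystem}
	F(T,\bfc)\equiv0\pmod{(T^Q-s)^b},\qquad s\in K_0,\quad\deg_T\bfc<k.
\end{equation}
We view it as a system over $K_0$ in the following unknowns, where $0\leq a<Q$ and $0\leq j<k$:
\begin{itemize}
\item $s$ and $su^{-Qd}$;
\item the coordinates of the $y_0c_i$ in the basis $u^aT^j$;
\item the coordinates of the $y_\infty c_i$ in the basis $u^{-a}(T/u^d)^j$.
\end{itemize}
The linear relations between these unknowns are included among the equations. The system does not depend on $t$, and its size and degree are bounded in terms of $D$ and $k$.

Each of our $t$ gives a solution with $s=t^Q$, and these solutions are distinct. They have height $O(d)$. Indeed, if $i\notin I_w$, then $c_i$ is the inverse modulo $\tau^k$ of some $c_{i'}$ with $i'\in I_w$, and so $\|c_i\|_w\leq(|z_i|_we_w)^k$. By Corollary~\ref{cor:count} over $K_0$, all but $O(q^{(1-2\epsilon)d})$ of these solutions have $\dim\Theta'>(1-3\epsilon)d$. Fix such a solution.

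Write $F(T,\bfc)=\tau^kG$. The linearization of \eqref{eq:jetsystem} is
\begin{equation}\label{eq:lin}
	J(T,\bfc)\,\dot\bfc\equiv-b\,\dot s\,\tau^{k-Q}G\pmod{\tau^k}.
\end{equation}
On the $K_0$-space of its solutions $\xi=(\dot s,\dot\bfc)$, define
\[
	N_w(\xi)=\max\Big(r_w^{-Q}|\dot s|_w,\ e_w^{-1}\max_{i\in I_w}\|\dot c_i\|_w\Big).
\]
The $u^a$ form an integral basis of $K/K_0$ at each finite place, and the $u^{-a}$ form one at $\infty$. If an unknown is integral at $w$, then so is the corresponding entry of any vector in $\Theta'$. Hence $N_w\leq1$ on $\Theta'$ for every $w$. On the other hand, suppose that $\dot\bfc\neq0$ and that its lowest coefficient in $\tau$ lies in $\ker J(t,z)$. Then rigidity gives
\begin{equation}\label{eq:vertical}
	\sum_w\log N_w(\xi)\geq d/D-\epsilon d.
\end{equation}
By \eqref{eq:lin}, this applies to every nonzero $\xi$ with $\dot s=0$.

The unit balls of the norms $N_w$ define a vector bundle of bounded rank on the projective line with function field $K_0$. A line subbundle of degree $a$ contains a nonzero $\xi$ with $\sum_w\log N_w(\xi)\leq-Qa$. Let $\bigoplus\cO(a_i)$ be the sum of the summands of nonnegative degree, so that $\sum(a_i+1)>(1-3\epsilon)d$. The coordinate $\dot s$ defines a map $\bigoplus\cO(a_i)\to\cO(d)$. If its kernel were nonzero, it would have degree at least $-3\epsilon d-O(1)$, and so would contain a line bundle of degree at least $-3\epsilon d-O(1)$. This contradicts \eqref{eq:vertical}, because $(3Q+1)\epsilon<1/(2D)$.

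Hence there is a single summand, and it provides $\xi$ with $\dot s\neq0$ and
\[
	\sum_w\log N_w(\xi)\leq-Qd+Q(3\epsilon d+1)<0.
\]
By \eqref{eq:lin} and \eqref{eq:vertical}, $\dot\bfc$ is divisible by $\tau^{k-Q}$. Its coefficient $v$ of $\tau^{k-Q}$ satisfies $J(t,z)v=-b\dot sG(t)$. Therefore
\[
	\bfc+\frac{v}{b\dot s}\,\tau^k
\]
is a $(k+1)$-jet. For $i\in I_w$ we have $|v_i/\dot s|_wr_w^k\leq e_w\lambda_w$, where $\lambda_w=N_w(\xi)r_w^Q/|\dot s|_w\geq1$. By the product formula, $\sum_w\log\lambda_w\leq Q(3\epsilon d+1)$. So the new defect is at most $5k\epsilon d$.
\end{proof}

\begin{lemma}\label{lem:rational}
Let $\bfc$ be a $k$-jet of defect less than $d$, with $k>2D$. Then each $c_i$ is congruent modulo $\tau^{k-2D}$ to a rational function of degree at most $2D$.
\end{lemma}

\begin{proof}
Put $\ell=2D+1$. It suffices to show that the $2\ell$ elements $\tau^j$, $\tau^jc_i$ with $0\leq j<\ell$ are linearly dependent in $K[\tau]/\tau^k$. Suppose that they are not. Let $\nu_1<\cdots<\nu_{2\ell}$ be the orders of vanishing that occur in their span. Let $\Delta\neq0$ be the determinant formed by their coefficients of $\tau^{\nu_1},\ldots,\tau^{\nu_{2\ell}}$.

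If $i\in I_w$, then
\[
	|\Delta|_w\leq e_w^\ell\,r_w^{\ell(\ell-1)-\sum\nu_j}\leq e_w^\ell\,r_w^{-\ell^2}.
\]
If $i\notin I_w$, multiply all the elements by the inverse of $c_i$. Passing to an echelon basis shows that this divides $\Delta$ by $z_i^{2\ell}$. So the same bound holds for $|\Delta/z_i^{2\ell}|_w$. The product formula now gives $0<2\ell Dd+\ell d-\ell^2d=0$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Let $k_0=6D^3$ and $\epsilon_{k+1}=5k\epsilon_k$, with $\epsilon_1>0$ so small that $\epsilon_{k_0}<1/(8k_0D)$. By Lemma~\ref{lem:extend}, all but $O(q^{(1-\epsilon_1)d})$ elements of $E$ have a $k_0$-jet of defect less than $d$. For such an element $t$, Lemma~\ref{lem:rational} gives a vector $R$ of rational functions of degree at most $2D$ with $R(t)=z$. For each original equation, $F_j(T,R)$ vanishes at $t$ to order at least $k_0-2D$ and has degree at most $D+2D^3$. So it is zero, contrary to the choice of $z$. Thus $\#E=O(q^{(1-\epsilon_1)d})$.
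\end{proof}

\section{Points of moderate height}

In this section $C$ is a curve as in Theorem~\ref{thm:main} or Theorem~\ref{thm:genusone}, of genus $g$. Implied constants may depend on $C$.

We recall some facts on semistable curves. Let $P\in C_\bft(K)$. Over a finite extension $K'$ of $K$, the minimal regular model of $C_\bft$ is semistable. Let $\omega$ be its relative dualizing sheaf, and put $h_\omega(P)=\deg P^*\omega/[K':K]$. For a nonzero tangent vector $v$ at $P$ and a place $w$, extended to $\overline K$, put $\|v\|_w^\st=|\omega_0(v)|_w$, where $\omega_0$ generates $\omega$ at the reduction of $P$. This does not depend on the choices, and
\begin{equation}\label{eq:stable}
	\sum_w\log\|v\|_w^\st=h_\omega(P).
\end{equation}
Any other semistable model gives a norm that is at least as large. Indeed, resolving its nodes does not change $\omega$, and the resolution is a blow-up of the minimal model.

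Fix a projective embedding of $\overline M_g$ over $\FF_q$, meaning the $j$-line if $g=1$. For a minimal semistable fibration over a projective curve, over any field, with a section $P$, we have
\begin{equation}\label{eq:moduli}
	\text{degree of the moduli map}\ \ll_g\ \omega\cdot P=-P^2.
\end{equation}
For $g=1$ the left side is $12\,\omega\cdot P$. For $g\geq2$, the Hodge index theorem applied to $\omega-(2g-2)P$ gives $\omega^2\leq4g(g-1)\,\omega\cdot P$. Moreover, $\omega^2$ is the degree of the pullback of the class $12\lambda-\delta$, which is ample on $\overline M_g$ by \cite[\S5]{Mumford}.

\begin{lemma}\label{lem:small}
There is $\gamma>0$ such that, for almost all $\bft$, every $P\in C_\bft(K)$ with $h_\omega(P)<\gamma d$ is generic.
\end{lemma}

\begin{proof}
Suppose first that the moduli map is not constant on $U$. Then some ratio $j$ of its coordinates lies in $L\smallsetminus K$, and $h(j(\bft))\ll h_\omega(P)$ by \eqref{eq:moduli}. Each of the $O(q^{d/2})$ elements of height at most $d/4$ equals $j(\bft)$ for $O(q^{(n-1)d})$ tuples. So if $\gamma$ is small, almost all fibres have no point with $h_\omega(P)<\gamma d$.

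Otherwise $g\geq2$, and all fibres are geometrically isomorphic to one fibre $C_0$ over $K$. These isomorphisms are unique up to the finite \'etale group scheme $\Aut(C_0)$, so they define a $K$-morphism $\cC\to C_0/\Aut(C_0)$. Composing with a nonconstant function gives $j\in L(C)\smallsetminus L$. On $C_0(\overline K)$, the function $h_\omega$ is a Weil height for an ample class, so $h(j(P))\ll h_\omega(P)+1$. For small $\gamma$, the value $a=j(P)$ therefore has height at most $d/8$, which leaves $O(q^{d/4})$ possibilities.

Each affine coordinate $x_i$ satisfies an irreducible equation $R_i(\bfT,j,x_i)=0$ of positive degree in $x_i$. Hence $R_i(\bfT,a,X)\neq0$ for every $a\in K$. Applying Lemma~\ref{lem:finite}(1) for each $a$ leaves $O(dq^{(n-1/4)d})$ exceptional tuples. Points where one of these functions is undefined are covered by Lemma~\ref{lem:finite}(2).
\end{proof}

For a power $Q$ of $p$, let $C^{(Q)}$ be the curve obtained by raising the coefficients of the equations of $C$ to the power $Q$. In the same way, points, tangent vectors and functions have twists $P^{(Q)}$, $v^{(Q)}$ and $\phi^{(Q)}$. They satisfy $\phi^{(Q)}(P^{(Q)})=\phi(P)^Q$ and $d\phi^{(Q)}(v^{(Q)})=d\phi(v)^Q$. The next lemma finds coordinates that detect the norm $\|\cdot\|^\st_w$, with a loss that does not grow with $Q$.

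\begin{lemma}\label{lem:coordinates}
There is a finite set $\cB\subseteq L^*$ containing $1$ with the following property. For each $Q$ there are nonzero $z_1,\ldots,z_N\in L(C^{(Q)})$ such that, for every $P\in C_\bft(K)$ outside a proper closed subset of $\cC$, every nonzero tangent vector $v$ at $P$ and every place $w$, some $i$ satisfies
\[
	|z_i(P^{(Q)})|_w\leq1,\qquad|dz_i(v^{(Q)})|_w\geq\mu_w^{-3}\,(\|v\|_w^\st)^Q.
\]
Here $\mu_w=\max_{\beta\in\cB}|\beta(\bft)|_w$.
\end{lemma}

\begin{proof}
There are a finite Galois extension $L'/L$, a projective variety $B$ over $\FF_q$ with function field $L'$, and a projective semistable curve $\cX\to B$ with generic fibre $C_{L'}$. To obtain them, choose marked points and a level structure over $L'$, and pull back the stable curve over the projective moduli scheme of \cite[2.24]{deJong}. Let $e=[L':L]$. Any $e$ points of $\cX$ lie in an affine open set $\cU$ on which $\omega_{\cX/B}$ has a generator $\omega_0$. As $\cX^e$ is quasi-compact, finitely many such $\cU$ suffice.

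For each $\cU$, choose generators $\phi_i$ of the $\FF_q$-algebra $\cO(\cU)$, and write their relative differentials as $d\phi_i=\psi_i\omega_0$. The $\psi_i$ vanish simultaneously only at the nodes. So they generate the unit ideal on the generic fibre, and $1=\sum_l\alpha_lf_l$ with $\alpha_l\in L'$ and $f_l$ in the ideal $(\psi_i)_i$ of $\cO(\cU)$. Let $(\theta_a)$ and $(\theta_a^*)$ be dual bases of $L'/L$. Let $\cB$ consist of $1$ and the nonzero coefficients of the minimal polynomials over $L$ of all the $\alpha_l$, $\theta_a$ and $\theta_a^*$.

Given $Q$, let $\phi$ run over all the $\phi_i$ and $\psi_i$, and put
\[
	\chi_a=\Tr_{L'/L}(\theta_a^*\phi^{(Q)})\in L(C^{(Q)}),\qquad\text{so that}\qquad\phi^{(Q)}=\sum_a\theta_a\chi_a.
\]
Our functions are the nonzero $\beta^j\chi_a$ with $\beta\in\cB$ and $-1\leq j\leq Q$.

Outside a proper closed subset, all these identities can be evaluated at $P$, and $P$ has $e$ lifts $P_1,\ldots,P_e\in\cX(\overline K)$. Fix $w$ and drop it from the notation. The values of $\alpha_l,\theta_a,\theta_a^*$ at the lifts have absolute value at most $\mu$. By properness the lifts extend to the valuation ring, and we choose $\cU$ containing all their reductions. Let $\rho=\max_{i,k}|\psi_i(P_k)|$, and number the lifts so that the maximum is attained at $P_1$. The relation $1=\sum\alpha_lf_l$ gives $\mu^{-1}\leq\rho\leq1$.

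We claim that one of the functions $\phi$ satisfies
\begin{equation}\label{eq:phi}
	|\phi(P_k)|\leq\rho\ \text{ for all }k,\qquad|d\phi(v)|\geq\rho\,|\omega_0(v)|\ \text{ at }P_1.
\end{equation}
If $\rho=1$, one of the $\phi_i$ will do. If $\rho<1$, then $P_1$ reduces to a node. \'Etale locally the family is $xy=f$, with $f$ a function on the base, and the derivation $\partial=x\partial_x-y\partial_y$ is dual to a generator of $\omega$. The $\psi_i$ generate the ideal $(x,y)$, so we may assume that $|x(P_1)|=\rho$. Write $x=\sum a_i\psi_i$ and apply $\partial$:
\[
	x=\sum(\partial a_i)\psi_i+\sum a_i\,\partial\psi_i.
\]
As $\partial$ takes values in $(x,y)$, the first sum has absolute value at most $\rho^2<\rho$ at $P_1$. So $|\partial\psi_i(P_1)|\geq\rho$ for some $i$, and $\phi=\psi_i$ satisfies \eqref{eq:phi}.

For this $\phi$ we have $|\chi_a(P^{(Q)})|\leq\mu\rho^Q$ for every $a$. Since $|\omega_0(v)|\geq\|v\|^\st$, we also have $|d\chi_a(v^{(Q)})|\geq\mu^{-1}\rho^Q(\|v\|^\st)^Q$ for some $a$. Choose $\beta$ with $|\beta(\bft)|=\mu$, and $-1\leq j\leq Q$ with $\mu^{-1}\leq\mu^{j+1}\rho^Q\leq1$. Then $\beta^j\chi_a$ is as required.
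\end{proof}

\begin{lemma}\label{lem:sections}
Let $k=K(T_2,\ldots,T_n)$. If $g=1$, number the variables so that the $j$-invariant is not in $k$. Suppose that $C^{(Q)}$ has infinitely many $\overline k(T_1)$-points of bounded degree in $T_1$. Then $g\geq2$, and $C$ is the base change of a curve over $k$.
\end{lemma}

\begin{proof}
Points of bounded degree are parametrized by a scheme of finite type. So there is a nonconstant family of them, parametrized by a curve $\Gamma$ over $\overline k$. On the minimal semistable model over a cover of the $T_1$-line, a general member has $P^2\geq0$. By \eqref{eq:moduli}, the moduli point does not depend on $T_1$. Thus $g\geq2$.

Let $C_a$ be a smooth fibre at a point $T_1=a\in k$. Over an open subset of the line, $I=\Isom(C_a,C)$ is finite \'etale, and the relative Frobenius identifies it with $\Isom(C_a^{(Q)},C^{(Q)})$. A geometric component of $I$ parametrizes nonconstant maps $\Gamma\dashrightarrow C_a^{(Q)}$, and distinct points in a general fibre of $I$ give distinct maps. But nonconstant maps to a curve of genus at least two do not deform. So every geometric component of $I$ has degree one over the line. The component through the identity of $C_a$ is defined over $k$, and it gives the required isomorphism.
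\end{proof}

\begin{proposition}\label{prop:moderate}
Let $\Lambda>0$. For almost all $\bft$, every $P\in C_\bft(K)$ with $h(P)\leq\Lambda d$ is generic.
\end{proposition}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let $k$ be as in Lemma~\ref{lem:sections}. If $C$ comes from $k$, we are done by induction, so assume that it does not. By Lemma~\ref{lem:small} we need only consider points with $h_\omega(P)\geq\gamma d$. By Lemma~\ref{lem:finite}(2) we may discard any fixed proper closed subset of $\cC$.

With $\cB$ as in Lemma~\ref{lem:coordinates}, we have $\sum_w\log\mu_w\leq\sum_\beta h(\beta(\bft))\leq Ad$ for a constant $A$. Choose $Q$ with $Q\gamma\geq3A+1$. Enlarge the list $z_1,\ldots,z_N$ of that lemma so that it generates $L(C^{(Q)})$. Let $F\subseteq K[\bfT,Z]$ be a finite system that generates the ideal of relations among the $z_i$ over $L$.

Outside a proper closed subset, $z=(z_i(P^{(Q)}))$ is a solution of $F(\bft,Z)=0$ with nonzero entries of height $O(d)$, and the kernel of the Jacobian is spanned by $dz(v^{(Q)})$. By Lemma~\ref{lem:coordinates} and \eqref{eq:stable},
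\[
	\sum_w\log\|dz(v^{(Q)})\|_w\geq Qh_\omega(P)-3Ad\geq d.
\]
So $z$ is rigid.

Fix a large $D$ and apply Theorem~\ref{thm:rigid} for each choice of $t_2,\ldots,t_n$. Its constants do not depend on this choice. For almost all $\bft$, all our points $(\bft,z)$ then lie in the set $\Sigma\subseteq\Af^n\times\Af^N$ of pairs $(\mathbf a,R(a_1))$, where $R$ is a vector of rational functions of degree at most $2D$ with $F(T_1,a_2,\ldots,a_n,R)=0$. This set is constructible, by Chevalley's theorem. By Lemma~\ref{lem:sections}, its fibre over the generic point of $\Af^n$ is finite. Hence our points lie in a fixed proper closed subset of $\cC$, and Lemma~\ref{lem:finite}(2) finishes the proof.
\end{proof}

For $g=1$ this proposition is Theorem~\ref{thm:genusone}.

\section{Points of large height}

From now on $g\geq2$. Height bounds for a single curve are well known. We need one that is uniform in $\bft$.

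\begin{lemma}\label{lem:height}
There is $\Lambda>0$ such that the following hold for almost all $\bft$.
\begin{enumerate}
\item If $C$ is not isomorphic to $C_1^{(p)}$ for any curve $C_1$ over $L$, then $h(P)\leq\Lambda d$ for all $P\in C_\bft(K)$.
\item If $C=C_1^{(p)}$, then every $P\in C_\bft(K)$ with $h(P)>\Lambda d$ equals $P_1^{(p)}$ for some $P_1\in C_{1,\bft}(K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\partial\colon L\to L(\bfT')$ be the derivation with $\partial u=1$ and $\partial T_i=T_i'$. Let $Y$ be the first jet scheme of $C$, which is a scheme over $L(\bfT')$. On an affine chart with equations $G(x)=0$, it is given by
\[
	G(x)=0,\qquad G^\partial(x)+\sum_i\frac{\partial G}{\partial x_i}(x)\,x_i'=0,
\]
where $G^\partial$ is obtained by differentiating the coefficients. By Lemma~\ref{lem:bound}, any fixed finite amount of data over $L(\bfT')$ can be specialized at $(\bft,d\bft/du)$ for almost all $\bft$. A point $P\in C_\bft(K)$ lifts to the point $(P,P')$ of the specialized jet scheme, where $P'=dP/du$.

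A regular function $f$ on $Y$ is given on each standard chart by a polynomial in $x,x'$ over $L(\bfT')$. At a place $w$, choose a chart in which the coordinates of $P$ are integral. Their derivatives are then integral too, even for $w=\infty$. So $|f(P,P')|_w$ is bounded by the largest absolute value of the specialized coefficients, and
\begin{equation}\label{eq:regular}
	h(f(P,P'))=O_f(d).
\end{equation}

The scheme $Y$ is a torsor under the tangent bundle $T_C$. Its class is $\kappa_u+\sum T_i'\kappa_i$, where $\kappa_u,\kappa_i\in H^1(C,T_C)$ are the Kodaira--Spencer classes of the partial derivatives of $L$. Suppose that this class is zero. Then every partial derivative lifts to $\cO_C$. Since $H^0(C,T_C)=0$, the lifts commute and their $p$-th powers vanish. By Cartier descent, $C$ is then defined over $L^p$.

In case (1) the torsor is therefore nontrivial. A nontrivial torsor under the tangent bundle of a smooth projective curve of genus at least two is affine. This is shown in the proof of \cite[Lemma 1]{BV}, from theorems of Martin-Deschamps and Tango. So finitely many regular functions embed $Y$ in an affine space, and the morphism $Y\to C$ is locally given by polynomials in them. By \eqref{eq:regular}, $h(P)=O(d)$.

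In case (2), embed $C$ by twisting an embedding of $C_1$. Then $Y=T_C$. If $P'=0$, the affine coordinates of $P$ are $p$-th powers, and $P=P_1^{(p)}$. Otherwise, view a basis of $H^0(C,\omega^{\otimes3})$ as regular functions on $T_C$. Their values at $P'$ are the coordinates of $P$ in the tricanonical embedding, so \eqref{eq:regular} gives $h(P)=O(d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $C_0=C$, and choose curves $C_{i+1}$ over $L$ with $C_i\cong C_{i+1}^{(p)}$ for as long as possible.

Suppose that the sequence stops. The theorem holds for its last curve, by Lemma~\ref{lem:height}(1) and Proposition~\ref{prop:moderate}. The twist of a generic point is generic. So Lemma~\ref{lem:height}(2) and Proposition~\ref{prop:moderate} carry the theorem from $C_{i+1}$ to $C_i$, and hence to $C$.

Suppose that it does not stop. Then the moduli point of $C$ is defined over $\bigcap_iL^{p^i}=\FF_q$. Over a finite field the field of moduli is a field of definition, so $C$ is a twisted form of a curve $C_*$ over $\FF_q$. Let $Q>1$ be a power of $q$ such that all automorphisms of $C_*$ are defined over $\FF_Q$. The relative Frobenius $\Isom(C_*,C)\to\Isom(C_*,C^{(Q)})$ is then an isomorphism of $\Aut(C_*)$-torsors, so $C^{(Q)}\cong C$.

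Let $\Phi\colon C\to C^{(Q)}\cong C$ be the resulting morphism over $L$. In the tricanonical embedding, $h(\Phi(P))=Qh(P)+O(d)$. Apply Lemma~\ref{lem:height}(2) to $C^{(Q)},C^{(Q/p)},\ldots,C^{(p)}$ in turn. If $\Lambda$ is large, then for almost all $\bft$, every $P\in C_\bft(K)$ with $h(P)>\Lambda d$ equals $\Phi(P_1)$ for some $P_1\in C_\bft(K)$ of smaller height. So every point of $C_\bft(K)$ is the image, under an iterate of $\Phi$, of a point of height at most $\Lambda d$. By Proposition~\ref{prop:moderate}, for almost all $\bft$ these points are generic, and so are their images.
\end{proof}

\end{document}
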